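\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1:}}
\begin{document}

\begin{center}
{\bf\large Quantum Differential Equations and the Length of the\\ Minimal Model Program}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $X$ be a smooth complex projective variety with pseudo-effective canonical class. We show that a minimal model program with ample scaling starting from $X$ has at most $\sum_i b_{2i}(X)$ distinct nef thresholds. In particular, $X$ reaches a minimal model in at most that many flips and divisorial contractions. There is no restriction on the dimension or on the singularities that appear. The proof recovers intersection numbers of the intermediate models from a single differential equation attached to $X$, modelled on the quantum differential equation.
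\end{abstract}

\section{Introduction}

In the 1990s Ruan \cite{R} proposed that quantum cohomology and the minimal model program (MMP) should govern one another. Hu \cite{H} proved blow-up formulas for Gromov--Witten invariants with this aim: to obtain information about a minimal model from a manifold birational to it. Iritani \cite{I} later decomposed the quantum cohomology of an arbitrary smooth blow-up, and Gonz\'alez--Woodward \cite{GW} treated the MMP of toric orbifolds. These results suggest that every step of the MMP splits off a nonzero piece of the quantum differential equation; see also \cite{HL}. If so, the rank of the cohomology of the initial manifold should bound the number of steps. The difficulty is that the intermediate varieties are singular, and in general have no Gromov--Witten theory.

On the birational side, flips exist by \cite{BCHM}, and termination with ample scaling has recently been established; see \cite{HW}, \cite{HuL}, \cite{HH}. Explicit topological bounds were known in low dimension. For a smooth threefold, Cascini--Zhang \cite{CZ} bound the number of flips by the Picard number. Han--Liu--Zhuang \cite{HLZ} prove effective termination for pairs of general type in dimension at most five, and remark that it is unclear whether explicit bounds like their threefold bound should be expected in dimension four or more.

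In this paper we prove the bound suggested by quantum cohomology, in all dimensions.

Throughout, $X$ is a smooth complex projective variety of dimension $n\ge2$ whose canonical class $K$ is pseudo-effective. Let $N^i(X)$ be the space of codimension $i$ cycles modulo numerical equivalence, and put
$$b(X)=\sum_i\dim N^i(X)\ \le\ \sum_i b_{2i}(X).$$
In an MMP $X=X_0\dashrightarrow X_1\dashrightarrow\cdots$ with scaling of an ample class $H$, let $H_i$ be the transform of $H$, and let
$$\lambda_i=\inf\{t\ge0: K_{X_i}+tH_i\text{ is nef}\}.$$
If $\lambda_i>0$, the next step contracts or flips a $K_{X_i}$-negative extremal ray on which $K_{X_i}+\lambda_iH_i$ vanishes. We call the positive $\lambda_i$ the \emph{thresholds}.

\hd{Theorem 1.1} \emph{Every MMP of $X$ with scaling of an ample $\Q$-divisor has at most $b(X)$ distinct thresholds, and terminates.}

\medskip
Two steps share a threshold only for special scaling classes. So we obtain

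\hd{Corollary 1.2} \emph{Every MMP of $X$ with scaling of a very general ample real class reaches a minimal model after at most $b(X)$ flips and divisorial contractions.}

\medskip
Blowing up points shows that in each dimension no bound can grow more slowly than linearly in $b(X)$.

The rationality theorem bounds the numerator of $\lambda_i$ in terms of the Cartier indices on $X_i$. We bound it in terms of $X$ alone.

\hd{Theorem 1.3} \emph{If the scaling divisor is ample and integral, every threshold is a rational number with numerator at most $b(X)$.}

\medskip
Here is the idea. Givental \cite{Gi} explained the quantum differential equation as a system satisfied by equivariant volumes of spaces of discs. In Section 3 we construct finite-dimensional substitutes for these spaces. They consist of polynomial curves in $\PP^N$ which osculate $X$ to a high order $m$ at the origin, and to a fixed order at many moving points. The moving points force every bubble near the origin to lie in $X$. We use fundamental classes rather than virtual ones, so all volumes are positive.

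In Section 4 we show that these volumes satisfy a differential equation of rank $b(X)$, to all orders in $1/m$. In Section 5 we show that, on the scale $\log m$, they compute the pull-backs of the classes $K_{X_i}+tH_i$ to a blow-up of $X$. Such an equation allows at most $b(X)$ changes of behaviour in $t$, and each threshold is one of them.

Quantum cohomology serves as a guide only. We do not identify our equation with the one defined by Gromov--Witten invariants. Nor do we treat uniruled varieties or programs without scaling. The recent termination theorems are not used.

The local analysis adapts ideas of Elkik \cite{El} and Drinfeld \cite{Dr}. The appearance of $K\log m$ in spaces of $m$-jets goes back to Green--Griffiths and Demailly \cite{De}. Discs and jets have recently been used to construct rational curves in characteristic zero \cite{DGX}, \cite{DG}.

\section{Preliminary Results}

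\subsection{The MMP with Scaling}

Fix a very ample divisor $H$ and an MMP with scaling of $H$. By \cite{BCHM} the $X_i$ are $\Q$-factorial, and for each $t_0>0$ only finitely many steps have $\lambda_i\ge t_0$. Fix $t_0$, and a smooth projective birational model $X'$ dominating $X$ and the varieties produced by these steps. We suppress pull-backs to $X'$.

For $t\ge t_0$ with $\lambda_i\le t\le\lambda_{i-1}$, where $\lambda_{-1}=\infty$, put $P(t)=K_{X_i}+tH_i\in N^1(X')$. This class is nef and big. The difference $K+tH-P(t)$ is effective and exceptional over $X_i$.

A \emph{test curve} is a very general complete intersection curve of base point free divisors, in $X'$ or in a prime divisor of $X'$. Let $\Gamma\subset X'$ be a very general complete intersection curve of very ample divisors.

\hd{Lemma 2.1} \emph{(a) The function $P(t)\cdot\Gamma$ is continuous and piecewise linear, with a corner at every threshold greater than $t_0$.}

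\emph{(b) Fix $t\ge t_0$. Suppose that $R\in N^1(X')$ is nonnegative on test curves, that $\Theta$ is effective, and that $\|R+\Theta-K-tH\|\le\epsilon$. Then $R\cdot\Gamma\le P(t)\cdot\Gamma+O(\epsilon)$.}

\hd{Proof} (a) The difference $(K_{X_i}+tH_i)-(K_{X_{i+1}}+tH_{i+1})$ is affine in $t$ and vanishes at $\lambda_i$. At $t=0$ it is effective and nonzero, by the negativity lemma.

(b) Up to an error $\epsilon$ we have $R-P(t)=Z^+-Z^-$, where $Z^\pm$ are effective without common components and $Z^+$ is exceptional over $X_i$. Choose an effective exceptional divisor $Z_0$ with $-Z_0$ ample over $X_i$. In each exceptional prime divisor $S$ choose a contracted test curve $C_S$.

Let $a\ge0$ be minimal with $aZ_0\ge Z^+$. If $a>0$, equality holds along some component $S$ of $Z^+$, and
$$-O(\epsilon)\le (Z^+-Z^-)\cdot C_S\le a\,Z_0\cdot C_S .$$
Since $Z_0\cdot C_S<0$, we get $a=O(\epsilon)$. $\Box$

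\subsection{Equivariant Volumes}

Let $Y$ be a $\C^*$-variety which is projective over an affine space whose coordinates have positive weights. Let $L$ be an equivariant ample real class, or a birational pull-back of one, whose sections have nonnegative weights. For an invariant subvariety $B$ put $\Psi(B)=\Psi(B;L)=\int_Be^L$. The integral is defined by localization, with the equivariant parameter set to $1$. We extend $\Psi$ linearly to cycles.

Let $V(B;L,\rho)=\lim_{\varepsilon\to0}\varepsilon^{\dim B}\dim H^0(B,L/\varepsilon)_{\le\rho/\varepsilon}$, where the subscript bounds the weight. Equivariant Riemann--Roch gives
\begin{equation}
\Psi(B;L)=\lim_{\varepsilon\to0}\varepsilon^{\dim B}\sum_we^{-\varepsilon w}\dim H^0(B,L/\varepsilon)_w=\int_0^\infty e^{-\rho}V(B;L,\rho)\,d\rho .\tag{2.1}
\end{equation}
We use four standard properties.
\begin{enumerate}
\item[(V1)] If $\varphi$ is a nonzero rational section of $L'$ on $B$ of weight $w$, then $\Psi(\dv\varphi)=(\partial_{L'}+w)\Psi(B)$.
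\item[(V2)] $\Psi(B;L)$ is positive. It is log-concave in $L$, by the Brunn--Minkowski inequality \cite{KK} and Pr\'ekopa's theorem. Also $\Psi(B;aL)\le a^{\dim B}\Psi(B;L)$ for $a\ge1$.
\item[(V3)] Suppose that all sections of $L/\varepsilon$ on a closed invariant set $Z$ have weight $>\rho/\varepsilon$. Then $Z$ is unstable at every level $\le\rho$. Hence $V(B;L,\rho)$ may be computed from sections on the normalization of $B\setminus Z$.
\item[(V4)] If $B$ is a cone in the affine space and $L=0$, then $\Psi(B)$ is a nonempty sum of products of $\dim B$ reciprocal weights. This follows by degenerating $B$ to a union of coordinate subspaces.
\end{enumerate}

\hd{Lemma 2.2} \emph{Suppose $\dim Y\le C_0m$. Let $\Phi:Y\dashrightarrow\PP^a$ be given by sections of $L'$ of weight at most $C_0m$, where $C_0L-L'$ is a nonnegative combination of line bundles having nonzero sections of weight $0$. Let $\Sigma\subset\PP^a$ be a subvariety. Let $B$ be the closure of a union of invariant codimension $\kappa$ components of $\Phi^{-1}(\Sigma)$. Then}
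$$\Psi(B)\le\deg\Sigma\cdot(Cm)^\kappa\,\Psi(Y),$$
\emph{where $C$ depends only on $C_0$.}

\hd{Proof} Let $\Pi$ be the graded linear series defining $V(\,\cdot\,;L,\rho)$, let $\Pi'$ define $\Phi$, and put $\beta=\dim B$. We use the intersection indices of \cite{KK}. The number $\beta!\,V(B;L,\rho)$ is the normalized count of the points cut on $B$ by $\beta$ general members of $\Pi$. Off the base locus these members cut $Y$ in dimension $\kappa$, and there the counted points are isolated in $\Phi^{-1}(\Sigma)$. The refined B\'ezout theorem \cite[\S12.3]{Fu} gives $\beta!\,V(B;L,\rho)\le\deg\Sigma\cdot[\Pi^\beta\Pi'^\kappa]_Y$. By multilinearity and monotonicity,
$$\frac{\epsilon^\kappa}{\beta!\,\kappa!}[\Pi^\beta\Pi'^\kappa]_Y\le V\big(Y;(1+C_0\epsilon)L,\rho+C_0m\epsilon\big).$$
Take $\epsilon=\kappa/m$, integrate against $e^{-\rho}$, and use (V2). $\Box$

\subsection{Jet Differentials}

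Let $E_{l,w}$ be the bundle of Green--Griffiths jet differentials of order $l$ and weight $w$ on $X'$. Its rank is asymptotic to $w^{ln-1}/((ln-1)!\,l!^n)$. Put $\alpha=\frac{w}{ln}(1+\frac12+\dots+\frac1l)$. Let $G$ be a $\Q$-divisor with $K_{X'}+G$ ample. Demailly's Morse inequalities for jet spaces \cite[\S2]{De} give, for $i\ge1$ and sufficiently divisible $w\gg l$,
\begin{equation}
h^i(X',E_{l,w}\otimes\alpha G)\le C\,\frac{w^{n+ln-1}(\log l)^{n-1}}{(n+ln-1)!\,l!^n},\tag{2.2}
\end{equation}
with $C$ independent of $l$.

\hd{Lemma 2.3} \emph{For such $w$, the global sections of $E_{l,w}\otimes\alpha G$ span a fraction $1-O(1/\log l)$ of the general fiber.}

\hd{Proof} Choose an ample $\Q$-divisor $A$ with $K_{X'}+G-nA$ ample. Let $S$ be the intersection of $n$ general members of $|\alpha A|$. By the Koszul complex, the cokernel of restriction to $S$ has dimension at most $\sum_{i\ge1}\binom ni h^i(E_{l,w}\otimes\alpha(G-iA))$. By (2.2) this is $O(1/\log l)$ times $\alpha^nA^n\operatorname{rank}E_{l,w}$, the dimension of the target. $\Box$

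\medskip
Multiplying by powers of a fixed twisted $1$-form extends this to all large $w$, at the cost of a twist that is bounded as $w\to\infty$.

\subsection{Differential Equations with a Large Parameter}

Let $m\to\infty$. Put $\tau=t\log m$ and $Q=\gamma_me^{-\tau}$, where $\gamma_m=m^{o(1)}$. Put $\theta=Q\partial_Q=-\partial_\tau$ and $\Lambda=\Q[m^{-1}][[Q]]$. An identity with coefficients in $\Lambda[m]$ holds \emph{to all orders} if, for every $r$ and every compact range of $t>0$, its sufficiently long truncations in $Q$ hold up to $O(m^{-r})$.

\hd{Lemma 2.4} \emph{Let $A$ be a $b\times b$ matrix over $\Lambda$. There is a set $S$ of at most $b$ positive rational numbers, with numerators at most $b$, which has the following property.}

\emph{Let $y_m(\tau)$ be vector functions, bounded by a power of $m$ on compact ranges of $t$. Suppose that $\theta y_m=mAy_m$ and $\psi_m=By_m$ to all orders, where $B$ is a row vector over $\Lambda[m]$. Suppose that near some $t_1\notin S$ the functions $\psi_m(t\log m)/\log m$ converge boundedly to a continuous function $g(t)$. Then $g$ is a polynomial near $t_1$.}

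\hd{Proof} Give $\C((m^{-1}))$ the absolute value with $\log|m|=1$. The system defines a differential module on the punctured open unit $Q$-disc, generated by the entries of $y$. Let $f_1(t)\ge\dots\ge f_b(t)\ge0$ be minus the logarithms of its intrinsic subsidiary radii at $\log|Q|=-t$. The residue characteristic is zero, and we use the following facts.
\begin{enumerate}
\item[(i)] If $\sum a_i\theta^i$ is the operator of a cyclic vector, the positive $f_i$ are the logarithms of the absolute values greater than $1$ of the roots of $\sum a_iT^i$ \cite[\S6.5]{K1}.
\item[(ii)] Each sum $f_1+\dots+f_i$ is continuous, piecewise affine and convex \cite[\S11.3]{K1}.
\item[(iii)] On an open annulus where this sum is affine and $f_i>f_{i+1}$, the first $i$ radii belong to a direct summand \cite[\S12.4]{K1}.
\item[(iv)] A module on an open annulus with all $f_i=0$ has a basis on which $\theta$ acts by a matrix over $\C[[m^{-1}]]$ \cite[\S3]{K2}.
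\end{enumerate}
Since $|mA|\le|m|$, every $f_i\le1$. By (i), $f=\sum f_i=\max_i\log|a_i/a_b|$, so its pieces have the form $c-dt$ with $c,d\in\mathbb Z$. Being convex and bounded, $f$ is nonincreasing. The intercepts $c$ therefore lie in $[0,b]$, and they drop strictly at each corner. Let $S$ be the set of corners. It has the stated size and numerators.

Let $t_1\notin S$, and let $i$ be the number of positive $f_j(t_1)$. Near $t_1$ the function $f-(f_1+\dots+f_i)$ is concave and nonnegative, and it vanishes at $t_1$. So it vanishes nearby. By (iii), $By=v'+v''$, where $v'$ lies in a summand with all $f_j>0$ and $v''$ in a summand with all $f_j=0$.

Truncate coefficients to Laurent polynomials in $m$ and $Q$. Then every element $v$ of the module gives functions $v_m$, defined up to $O(m^{-r})$ for any $r$, and $(\theta v)_m=\theta v_m$ to that accuracy.

Take a small closed interval near $t_1$ and not containing $t_1$. By (i), the constant term of the minimal operator of $v'$ dominates there. So $v'=\sum_{j\ge1}\theta^j(\epsilon_jv')$ with $|\epsilon_j|<1$. By iteration the $\epsilon_j$ can be made arbitrarily small. Integration by parts then shows that $v'_m\to0$ as a distribution in $t$, on both sides of $t_1$.

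By (iv), on a full neighborhood of $t_1$ the function $v''_m$ is within $o(1)$ of a solution $h_m$ of an equation $p_m(\theta)h_m=0$. Here $p_m$ is monic with coefficients in $\C[m^{-1}]$. (Errors grow by only a fixed power of $m$ on $\tau$-intervals of length $O(\log m)$.) Factor $p_m=p'_mp''_m$, where the roots of $p'_m$ tend to $0$ and $p''_m(0)\to a\ne0$. The roots of $p'_m$ are bounded by a negative power of $m$. So $p''_m(\theta)h_m/\log m$ solves an equation in $t$ which converges to $\partial_t^{\deg p'_m}=0$. It converges weakly to $ag$ on both sides of $t_1$. Hence it converges on the whole neighborhood to one polynomial, which equals $ag$. $\Box$

\section{Spaces of Discs}

\subsection{The Construction}

Embed $X$ in $\PP^N$ by $H$. Let $\cN$ be the normal bundle, $\nu=N-n$ its rank, and $\hat X$ the affine cone. Let $F$ be a tuple of forms of one degree $k$ generating the ideal sheaf. Choose coordinates $y_0,\dots,y_N$ general with respect to $X$ and $X'$, and put $\Delta_i=X\cap\{y_i=0\}$. Then
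\begin{equation}
\text{the fields }y_i\partial/\partial y_i\text{ span the normal space at every point of }\hat X\setminus0.\tag{3.1}
\end{equation}
Since the Euler field is tangent to $\hat X$, any one index may be omitted.

Fix an integer $c\ge k$, large enough for Lemma 3.1. For a large integer $m$ put $E=\lfloor m/\log m\rfloor$. Take integers $0\le d_i\le2E$ and offsets $0\le s,s_i\le m/4$, for $0\le i\le N$. Write $|d|=\sum d_i$. \emph{The offsets are zero unless mentioned.} Constants $C$ never depend on $m$, $d$ or the offsets.

Consider scalars $\eta_i$ and polynomials $q_i,w_i,G_i$ in $x$ such that
$$q_i\ne0,\quad\deg q_i\le d_i,\qquad w_i(0)=1,\quad\deg w_i\le2m,\qquad\deg G_i\le3m,$$
and $(\eta,G)\ne0$. Put
$$u_i=\eta_iw_i+x^{m-s_i}G_i,\qquad f_i=q_iu_i,\qquad q=\prod_iq_i .$$
Divide by the torus action $(q_i,\eta_i,G_i)\mapsto(a_iq_i,\,aa_i^{-1}\eta_i,\,aa_i^{-1}G_i)$. The quotient $A_d$ is smooth, and projective over the affine space of the $w_i$.

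The coefficients of $\eta_iq_i$ and the products of coefficients of $G_i$ and $q_i$ generate a line bundle $\cH$. The coefficients of $q_i$ generate a line bundle $\cQ_i$. Rescaling $x$ defines a $\C^*$-action for which the coefficients of $x^a$ in $q_i$, $w_i$, $u_i$ and $f_i$ have weight $a$. We use the ample classes
$$L=\tau\cH+\sum_i\sigma_i\cQ_i,\qquad\tau,\sigma_i\ge1 .$$

Let $M^+_d\subset A_d$ be defined by two conditions.
\begin{enumerate}
\item[(1)] $\deg q_i=d_i$ and $f(0)\ne0$. At each nonzero root of $q$, the vector $f$ and every $u_i$ are nonzero.
\item[(2)] $x^{m-s}q^c$ divides $F(f)$.
\end{enumerate}
Let $M_d^\circ\subset M^+_d$ be the open set where all $\eta_i\neq0$. Let $M_d$ be the closure of $M_d^+$, and $D_i$ the closure of $M^+_d\cap\{\eta_i=0\}$.

By the Chinese remainder theorem and (3.1), condition (2) can be solved locally for jets of those $u_i$ with $f_i\ne0$ at the point in question. This leaves the $q_i$ and the vanishing $\eta_i$ free. So $M^+_d$ is smooth of codimension $\nu(m-s+c|d|)$, and $M^\circ_d$ is dense in it. Vanishing of $q$ to order $\ell$ at $0$ is a condition of codimension at least $\ell$ on it. Generically $q$ has simple nonzero roots. Since $X$ and the $\Delta_i$ are irreducible, $M_d$ is irreducible and $D_i$ is a prime divisor. We have
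\begin{equation}
\dim M_d=\dim M_0-(c\nu-1)|d|.\tag{3.2}
\end{equation}
Evaluation at $0$ gives a rational map $M_d\dashrightarrow X'$. Let $\ev:\tilde M_d\to X'$ be the closure of its graph.

\subsection{Local Structure}

\hd{Lemma 3.1} \emph{For large $c$, the closure of $\{(y,a,v):F(y)=ay_0^cv,\ ay_0\ne0\}$ is preserved by a polynomial vector field with $\dot a=1$, $\dot y_0=0$, and $\dot y_i$ divisible by $y_i$. The same holds for every index in place of $0$.}

\hd{Proof} Write $\partial_i=y_i\partial/\partial y_i$. By (3.1), the $\partial_i$ with $i\ne0$ give a split injection of the conormal module of the affine variety $\hat X\cap\{y_0\ne0\}$ into a free module. So there are linear forms $\phi_i$ and a quadratic map $\chi$, with coefficients in $\C[y,y_0^{-1}]$, such that $\sum_{i\ne0}\partial_iF\cdot\phi_i(F)=F+\chi(F)$. Take $c$ larger than their pole orders, and put
$$\dot y_i=y_iy_0^c\,\phi_i(v),\qquad\dot v=y_0^c\,\chi(v).$$
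On the given set we have $\sum\partial_iF\cdot\phi_i(v)=v+ay_0^c\chi(v)$. Hence the derivative of $F-ay_0^cv$ vanishes there. $\Box$

\medskip
Consider a point of $A_d$ satisfying (2) with $\eta\ne0$. After relabelling, normalize $\eta_0=1$. Let $\ell_i$ be the order of $q_i$ at $0$. Near the point write $q_i=p_iq_i'$, where $p_i$ is monic of degree $\ell_i$ with roots near $0$, and $q'_i(0)=1$. Put $p=\prod p_i$.

Replace $w_i,G_i$ by $q_i'w_i,q_i'G_i$, regarded as bounded holomorphic functions on a small disc. Then $f_i=p_iu_i$. We call $(\eta,p_i,w_i,G_i)$ the \emph{local datum}. Local data form a Banach manifold.

For $1\le\mu\le m$, call a datum \emph{$\mu$-good} if $f$ has no zero on the disc, each $u_i$ is nonzero at $0$ and at the roots of $p$, and
$$F(f)=x^\mu p^ch$$
with $h$ holomorphic. Let $\cL_\mu$ be the closure of the $\mu$-good data. It is the preimage of an algebraic variety under reduction modulo $x^\mu p^c$. So it is locally a finite-dimensional analytic set times a Banach ball, and components and multiplicities make sense on it.

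\hd{Lemma 3.2} \emph{(a) Up to smooth factors, $M_d$ is locally the product of $\cL_{m-s}$ and a germ attached to the roots of the $q'_i$. This is compatible with the jets of $w,G,h$ of order at most $m/2$. The set $M_d^\circ$ corresponds to the product of the good data and a dense open set.}

\emph{(b) For $\mu\le\mu'$ there are local isomorphisms $\cL_{\mu'}\cong\cL_\mu$ which preserve good data, $\eta$, the $p_i$, and the jets of $w,G,h$ of order less than $\mu$. For each $r<\mu'$, the $r$-jet at $0$ of the image depends only on $\eta$, the $p_i$ and the $r$-jet of $(w,G,h)$, in a way independent of $\mu'$. There are also automorphisms of $\cL_\mu$ which rescale the jets of $h$ of order less than $\mu$ and preserve those of $w,G$.}

\emph{(c) Every datum in $\cL_\mu$ determines holomorphically a disc $\tilde f$ in $\hat X$. Each $\tilde f_i$ is $f_i$ times a unit congruent to $1$ modulo $x^\mu$.}

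\hd{Proof} (a) Conditions (1) and (2) split into conditions near $0$ and conditions at the roots of $q'=\prod q_i'$, which may include $\infty$. The latter involve only the $q'_i$ and the residues modulo $q'^c$ of the forms $f_i/q'_i$ on $\PP^1$. These data and the local datum modulo $x^{\lceil3m/2\rceil+1}p^c$ can be varied independently. This follows from the Chinese remainder theorem, since $c|d|=o(m)$.

(b), (c) Put $a_\mu=x^\mu\prod_{i\ne0}p_i^c$. A datum in $\cL_\mu$ gives a disc $(f,a_\mu,h/u_0^c)$ in the variety of Lemma 3.1. At each $x$ apply the flow until $a$ takes a new prescribed value. We may prescribe $a_{\mu'}$, a constant multiple of $a_\mu$, or $0$. On a small disc the flow time is small and divisible by $x^\mu$. The flow multiplies each $f_i$ by a unit, and we multiply $w_i$ and $G_i$ by that unit. The reverse flow gives the inverse map. The assertions about jets hold because the flow acts pointwise in $x$. $\Box$

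\subsection{Estimates}

Lemma 3.2 does not apply where all $\eta_i$ vanish. This locus contributes very little.

\hd{Lemma 3.3} \emph{Let $B$ be an invariant cycle in $\{\eta=0\}$, of total degree at most $C^m$ in the coordinates $(q_i,G_i,w_i)$. Then $|\Psi(B)|\le C^me^{-\tau m/2}m^{-\dim B}$.}

\hd{Proof} On the toric variety $Y=\{\eta=0\}$ the sections of $\cH$ have weight at least $3m/4$. Counting monomials in (2.1) gives
$$\Psi(Y)\le\frac{e^{-3\tau m/4}\,\tau^N}{\big((2m)!\,(3m)!\big)^{N+1}\prod d_i!}\le C^me^{-\tau m/2}m^{-\dim Y}.$$
Shift the linearization so that the least weight is $0$, and apply Lemma 2.2 to the coordinate embedding of $Y$. $\Box$

\medskip
Lemma 3.3 applies to every cycle in $\{\eta=0\}$ met below. Each is obtained from $O(m)$ equations of bounded degree, once the quotient in (2) is included among the variables.

For very general $y\in X$ let $C_y\subset M_d$ be the affine cone where $f(0)$ is nonzero and represents $y$. Put $W=W_d=\Psi(C_y)$. When offsets are present we also write $W_d(s,s_\bullet)$.

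\hd{Lemma 3.4} \emph{(a) We have $W\ge(Cm)^{-\dim C_y}$ and}
$$W_d\le W_0\,\frac{(Cm)^{c\nu|d|}}{\prod d_i!},\qquad W_d(s,s_\bullet)\le C^{\,s+\sum s_i}\,m^{-\nu s}\,W_d .$$
\emph{(b) The fixed locus $\{q_i=w_i=1,\ G=0\}$ of $M_d$ is $X$. Up to codimension one, the localized fundamental class of $M_d$ along it is $W(1+c_1(\cN)\log m+O(1))$, where $O(1)$ is a bounded divisor class.}

\emph{(c) $\bar C_y\setminus C_y\subset\{\eta=0\}$, and $\Psi(\bar C_y)=W(1-O(e^{-\tau m/4}))$ for $\tau\ge C$.}

\hd{Proof} Work on the chart where $\eta\ne0$ and all $q_i(0)=1$. Divide $u_i$ by $q^c$ in increasing powers of $x$. The remainder $r_i$ involves only the top $c|d|$ powers allowed in $u_i$. Use its coefficients as coordinates in place of the top coefficients of $G_i$.

The conditions at the roots of $q$ involve only the $q_i$ and $r_i$. Their closure is a cone $\mathcal E$, invariant under scaling $r$. Divisibility by $x^{m-s}$ does not involve $r$. It defines a subvariety which is smooth over the space of the $q_i$. Its normal bundle along $X$ consists of copies of $\cN$ with weights $0,\dots,m-s-1$. On this chart $M_d$ is the fiber product of these two varieties over the space of the $q_i$.

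The condition at $0$ therefore contributes $\prod_{0<a<m-s}\prod_{\xi}(a+\xi)$ to the localized class, where $\xi$ runs over the Chern roots of $\cN$. The only coordinates twisted by $H$ are the $O(m)$ coefficients of $G$ and $r$, and their weights are at least $m/2$. By (V4) they contribute $O(1)H$. This proves (b).

The lower bound in (a) is (V4). The cone $\mathcal E$ is a component of the zero set of $c\nu|d|$ equations of weight at most $Cm$. So (V1) gives the first upper bound. The dependence on $s$ is explicit in the product above. Raising $s_i$ by one replaces $C_y$ by the product of two factors. The first is a component of the divisor of the top coefficient of $G_i$. The second is a line of weight at least $m/2$, since the new lowest coefficient can be absorbed into $w_i$. By (V1) this multiplies $W$ by at most $C$.

(c) Suppose that an arc in $C_y\cap M_d^\circ$ tends to a point with $\eta\ne0$ and $f(0)=0$. Lemma 3.2(c) gives a map from a bidisc to $\hat X$ with an isolated zero. Along $x=0$ it represents $y$. Resolving the induced meromorphic map to $X$ produces a rational curve through $y$. This is impossible, because $K$ is pseudo-effective and $y$ is very general.

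Thus $\partial_\tau\Psi(\bar C_y)=\Psi(\dv f_0(0))$ is bounded by Lemma 3.3. As $\tau\to\infty$ only the vertex of $C_y$ contributes to the localization formula, and it contributes $W$. Integrate, and use the lower bound in (a). $\Box$

\medskip
Define $R_d\in N^1(X')$ by $R_d\cdot\gamma=\int_{\tilde M_d}e^L\ev^*\gamma$. Define $R(B)$ in the same way for an invariant subvariety $B\subset\tilde M_d$. If $B$ dominates $X'$, a test curve pulls back to an effective cycle on $B$, so $R(B)$ is nonnegative on test curves. If $\ev(B)$ is a divisor, $R(B)$ is that divisor times $\Psi$ of the general fiber. Otherwise $R(B)=0$.

Let $W^{(i)}$ be the limit as $\tau\to\infty$ of $\Psi$ of the fiber of $D_i$ over a general point of $\Delta_i$. It is a function of $\sigma_0,\dots,\sigma_N$.

\hd{Lemma 3.5} \emph{We have $0\le W^{(i)}\le W$. For $\tau\ge C$ there are an effective divisor $\Theta$ and a class $R'$, nonnegative on test curves, such that}
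\begin{equation}
\begin{split}
R_d+R'+\Theta={}&W\big(\tau H+(K+(N+1)H)\log m+O(1)\big)\\
&-\sum_i\Big(\int_{\sigma_i}^\infty(W-W^{(i)})\,d\sigma_i\Big)H .
\end{split}\tag{3.3}
\end{equation}
\emph{The integrals are taken along the path which lowers $\sigma_0,\dots,\sigma_N$ from $\infty$ one at a time. Moreover,}
\begin{equation}
\Psi(M_d)\le C(\tau+\log m)^nW.\tag{3.4}
\end{equation}

\hd{Proof} Let $\tau\to\infty$ and then all $\sigma_i\to\infty$. Only the fixed locus of Lemma 3.4(b) survives, so $R_d-\tau WH$ tends to $W(c_1(\cN)\log m+O(1))$.

Now lower the $\sigma_i$, keeping $\tau=\infty$. Only the open set $f(0)\ne0$ contributes. On it, $\ev^*\Delta_i=\dv\eta_i+\dv q_i(0)$. Over a general point of $\Delta_i$ the left side has volume $W$. The first term on the right has volume $W^{(i)}$, by Lemma 3.2(a). So (V1) shows that $\partial_{\sigma_i}R_d$ is $(W-W^{(i)})H$ plus an effective divisor.

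Finally lower $\tau$. On $\tilde M_d$ we have $\cH=\ev^*H+Z$, where $Z$ is the effective divisor on which $f(0)$ vanishes. Hence $\partial_\tau R_d=\Psi(\bar C_y)H+R(Z)$. Together with Lemma 3.4(c), this gives (3.3).

Put $a_j=\int_{\tilde M_d}e^L\ev^*H^j$. Apply log-concavity in the direction $\ev^*H$ to the irreducible preimage of a general codimension $j$ linear section. This gives $a_ja_{j+2}\le a_{j+1}^2$. Therefore $a_0\le a_n(a_{n-1}/a_n)^n$, and (3.4) follows from (3.3). $\Box$

\medskip
We now sum over degrees. Put
$$\zeta=\frac{m^{1-c\nu}}{(\log m)^2},\qquad\Omega=\sum_{d_i\le E}\zeta^{|d|}W_d,\qquad\operatorname{Av}(z_d)=\Omega^{-1}\sum_{d_i\le E}\zeta^{|d|}z_d .$$
By Lemma 3.4(a), $\zeta^{|d|}W_d\le W_0\prod_i(Cm/\log^2m)^{d_i}/d_i!$. Hence, for large $m$,
\begin{equation}
\sum_{E/2<\max d_i\le2E}\zeta^{|d|}W_d\le e^{-E}\,\Omega .\tag{3.5}
\end{equation}

The next lemma says that the divisors $D_i$ are negligible on average.

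\hd{Lemma 3.6} \emph{Let $s=0$, let all $s_j\le E$, and let $C\le\tau=O(\log m)$. For $1\le J\le E$, both $\operatorname{Av}\Psi(D_i)$ and $\operatorname{Av}W^{(i)}$ are at most}
$$C^{\sum s_j}\,m^2\left(\frac{CJe^{\sigma_i}\log^2m}{m}\right)^J.$$

\hd{Proof} Let $D_i^+$ be the corresponding divisor for the parameters $d_i+1$, $s+c$ and $s_i+1$. The substitution $q_i\mapsto xq_i$ leaves $f$ and condition (2) unchanged on $D_i$. It identifies $D_i$ with a component of $\dv q_i(0)$ on $D_i^+$, and raises the weights of $\cQ_i$ by one. By (V1),
$$\partial_{\sigma_i}\Psi(D_i^+)\ge e^{-\sigma_i}\Psi(D_i).$$
Also by (V1), $\Psi(D_i)$ increases with $\sigma_i$. Integrate over an interval of length $1/J$, and repeat $J$ times. This bounds $\Psi(D_i)$ by $(Je^{\sigma_i+1})^J$ times the volume, at $\sigma_i+1$, of the divisor with parameters $d_i+J$, $cJ$ and $s_i+J$.

That volume is at most $\Psi(\dv f_i(0))=\partial_\tau\Psi(M)\le Cm\Psi(M)$, where $M$ is the space with these parameters. Let $d^+$ be its degree. By (3.4) and Lemma 3.4(a), the volume is at most $C^{J+\sum s_j}m^{2-c\nu J}W_{d^+}$. Multiply by $\zeta^{|d|}=\zeta^{-J}\zeta^{|d^+|}$, sum, and use (3.5).

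The same argument applies to the fibers over a general point of $\Delta_i$. In the last step one uses $W^{(i)}\le W$. $\Box$

\section{The Differential Equation}

From now on all $\sigma_i=1$, and $\tau=t\log m$ with $t$ in a compact subset of $(0,\infty)$. Put
$$Q=(e\log^2m)^{-(N+1)}e^{-\tau}.$$

Let $J_r$ be the space of $r$-jets of curves in the smooth variety
$$\{(y,v):y\in\hat X\setminus0,\ v\in\operatorname{im}dF(y)\},$$
modulo the scalings $(y,v)\mapsto(ay,a^{k-c(N+1)}v)$. It is an iterated affine bundle over $X$. The torus $T=(\C^*)^2$ acts on it by rescaling $x$ and $v$.

For $r<m/2$, the jets of
$$f\quad\text{and}\quad v=\frac{F(f)}{x^m\prod_if_i^c}$$
define a map $M_d^\circ\to J_r$. It is smooth by (3.1) and Lemma 3.2(a). A function of $T$-weight $(\omega,\omega')$ pulls back to one of weight $\omega+m\omega'$.

Let $\Sigma$ be a $T$-invariant cycle of codimension $\kappa$ in $J_r$. Let $[\Sigma]_d$ be the closure in $M_d$ of its pull-back, and put
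$$\langle\Sigma\rangle=m^{-\kappa}\operatorname{Av}\Psi([\Sigma]_d).$$
By Lemma 2.2 and (3.4), $\langle\Sigma\rangle=O(\log^nm)$.

\hd{Proposition 4.1} \emph{Let $\Sigma\subset J_r$ be an invariant subvariety. Let $\varphi$ be a nonzero rational section of $aH$ on $\Sigma$, of weight $(\omega,\omega')$. There are invariant cycles $\Sigma_j$ in jet spaces, independent of $m$, such that to all orders}
\begin{equation}
\Big(\frac am\partial_\tau+\frac\omega m+\omega'\Big)\langle\Sigma\rangle=\langle\dv\varphi\rangle+\sum_{j\ge1}Q^j\langle\Sigma_j\rangle .\tag{4.1}
\end{equation}

\hd{Proof} Let $\kappa=\operatorname{codim}\Sigma$, and let $\mathfrak D_d$ be the divisor of $\varphi$ on $[\Sigma]_d$. By (V1), the left side of (4.1) is $m^{-\kappa-1}\operatorname{Av}\Psi(\mathfrak D_d)$. The components meeting $M_d^\circ$ give $\langle\dv\varphi\rangle$. The components in $\{\eta=0\}$ are negligible, by Lemmas 3.3 and 3.4(a).

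Let $B$ be any other component. By Lemma 3.2(a), near its general point $\mathfrak D_d$ is pulled back from a divisor $\mathfrak D$ on the corresponding cycle in $\cL_m$. In particular, at that point $\deg q_i=d_i$ and the nonzero roots satisfy (1). At that point let $I=\{i:\eta_i=0\}$, let $\ell_i=\operatorname{ord}_0q_i$, and let $j=\min_{i\notin I}\ell_i$. Then $j\le E$ is the order of $f$ at $0$. If $I$ is empty, then $j\ge1$.

\medskip\noindent{\bf Step 1: Removing the base point.}
Divide $f$ by $x^j$. For $i\notin I$ this divides $q_i$ by $x^j$. For $i\in I$ it replaces the offset $s_i=0$ by $s_i=j$. Condition (2) persists because $c\ge k$. So $B$ is identified with a subvariety $B'$ of a space $M_{d'}$, and $B'$ meets $M^+_{d'}$. Here $|d|-|d'|=j'$, where $j'=j(N+1-|I|)$. Comparing linearizations and using (3.2), we get
\begin{equation}
\Psi(B)=e^{-j\tau-j'}\Psi(B'),\qquad\operatorname{codim}B'=\kappa+1+(c\nu-1)j'.\tag{4.2}
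\end{equation}
The number of roots remaining at $0$ is at most $\operatorname{codim}B'$. Hence $\ell:=1+\sum\ell_i\le C(j+1)$. If $i\in I$, then $B'\subset D_i$.

\medskip\noindent{\bf Step 2: Finite determination.}
The divisor $\mathfrak D$ is defined in every $\cL_\mu$ with $\mu>r$, using $v=h/\prod u_i^c$. The isomorphisms of Lemma 3.2(b) preserve it. In $\cL_\mu$ it is pulled back from the space of data modulo $x^{2\mu}p^c$.

First take $\mu=r+1$, and put $\mu_1=2r+2+c\ell$. At a point with $p_i=x^{\ell_i}$, the germ of $\mathfrak D$ then depends, up to smooth factors, only on $\eta$ and the jets of $w,G,h$ of order less than $\mu_1$. So $B$ is a component of the locus where $\operatorname{ord}_0q_i=\ell_i$, where $F(f)$ has the order required by (2), and where these jets lie in some variety $\Sigma'$. The multiplicity of $B$ is determined by $\Sigma'$.

Next take $\mu=\mu_1$. The isomorphism with $\cL_m$ now preserves these jets. The truncated data have $O(\ell)$ coordinates. Add as variables the quotients in the polynomial divisions and the remainder of $x^m$. Then the cycle defined by $\Sigma$ is a union of components of the zero set of $O(\ell)$ equations of bounded degree, together with the equations that determine this remainder. By repeated squaring, the latter can be written as $O(\ell\log(m/\ell))$ equations of bounded degree in auxiliary variables. By B\'ezout's theorem, the varieties $\Sigma'$ with given $j$, counted with absolute multiplicities, have total degree at most
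\begin{equation}
\big(Cm/(j+1)\big)^{C(j+1)}.\tag{4.3}
\end{equation}
If $I$ is empty, absorb $x^mG_i/\eta_i$ into $w_i$. Then $m$ disappears from $\cL_\mu$, and the total degree is at most $C^j$.

All the jets involved are ratios of sections on $M_{d'}$ of bounded degree and of weight $O(m)$. So Lemma 2.2 applies to $B'$.

\medskip\noindent{\bf Step 3: The components with $I$ nonempty.}
Apply Lemma 2.2 inside $D_i$, for some $i\in I$. Note that $\zeta m^{c\nu-1}\le1$. Use (4.2), (4.3), and Lemma 3.6 with $J=\lfloor m/\log^3m\rfloor$. The components with given $j$ contribute at most
$$m^C\,e^{-j\tau}\big(Cm/(j+1)\big)^{C(j+1)}e^{-J}.$$
Choose $\epsilon>0$ small compared with the lower bound for $t$. If $j\le m^{1-\epsilon}$, the factor $e^{-J}$ dominates. If $j>m^{1-\epsilon}$, the product of the two middle factors is at most $1$. So the sum over $j$ is smaller than every power of $m$.

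\medskip\noindent{\bf Step 4: The components with $I$ empty.}
Here $j'=j(N+1)$, all offsets are zero, and
$$\zeta^{j'}m^{(c\nu-1)j'}e^{-j\tau-j'}=Q^j .$$
Removing the base point replaces $(f,v)$ by $(x^{-j}f,\,x^{(c(N+1)-k)j}v)$. By Step 2, the occurrence and multiplicity of $B$ are determined by a jet of this pair of order $O(j)$. The rule is independent of $m$ and $d$.

Let $\Sigma_j$ be the resulting algebraic cycle in the jet space. It can be read off from any one $M_d$ with all $d_i$ large compared with $j$. It is invariant under the $\C^*$-action of $M_d$, and under rescaling $v$ by Lemma 3.2(b). So it is $T$-invariant. For every $d$, the cycles $B'$ with their multiplicities add up to exactly $[\Sigma_j]_{d'}$.

For fixed $j$ these components therefore contribute $Q^j\langle\Sigma_j\rangle$, except that the sum runs over $d'_i\le E-j$. The difference is negligible by (3.5). Finally, Lemma 2.2, the degree bound $C^j$ and (3.4) bound their contribution by $(CQ)^j\log^nm$, uniformly in $j$. This controls the tail of the series. $\Box$

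\hd{Proposition 4.2} \emph{Let $b=b(X)$. There are vector functions $y_m=O(\log^nm)$ with $b$ entries, and a $b\times b$ matrix $A$ over $\Lambda$, such that $\theta y_m=mAy_m$ to all orders. For every invariant cycle $\Sigma$ there is a row vector $B$ over $\Lambda$ with $\langle\Sigma\rangle=By_m$ to all orders.}

\hd{Proof} The rational Chow groups of $X$ are spanned by products of Segre classes. So they are spanned by push-forwards of complete intersections of very ample divisors on towers of projective bundles. Represent a class $\xi$ by very general cycles of this kind, and pull it back to the jet spaces.

On the corresponding tower over $\tilde M_d$, such a complete intersection has no component outside the part over $M_d^\circ$. Hence $\Psi([\xi]_d)=\int_{\tilde M_d}e^L\ev^*\xi$. By localization this pairs $\xi$ with an algebraic class. So $\langle\xi\rangle$ depends only on the numerical class of $\xi$. Let the entries of $y_m$ be the functions $\langle\xi\rangle$ for a homogeneous basis of $\bigoplus N^i(X)$.

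The $T$-equivariant Chow group of $J_r$ is the Chow group of $X$ with two polynomial variables adjoined. By \cite[Theorem 2.1]{Br}, it is generated over these variables by invariant subvarieties. The relations equate the divisor of a semi-invariant rational function on a subvariety with its weight times that subvariety.

Proposition 4.1 with $a=0$ says that $\langle\,\cdot\,\rangle$ satisfies these relations modulo $Q$, when the two variables are set to $1/m$ and $1$. So $\langle\Sigma\rangle$ is a $\Q[m^{-1}]$-combination of the entries of $y_m$ and of terms $Q^j\langle\Sigma''\rangle$ with $j\ge1$. Iterating gives $B$.

Now apply Proposition 4.1 to the basis cycles, with $a=1$ and $\varphi$ a general linear form. Rewriting the right side as above gives $A$. $\Box$

\section{Intersection Numbers on the Blow-up}

Put $\psi_m(\tau)=\operatorname{Av}(R_d\cdot\Gamma)$. Since $\Gamma$ is very general, $\psi_m=m^{n-1}\langle\Sigma\rangle$, where $\Sigma\subset J_0$ is the preimage of the image of $\Gamma$ in $X$.

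\hd{Proposition 5.1} \emph{For $t>t_0$ we have $\psi_m(t\log m)/\log m\to P(t)\cdot\Gamma$. The convergence is bounded on compact sets.}

\hd{Proof} Boundedness follows from (3.3).

\medskip\noindent{\bf Upper bound.}
Fix $\epsilon>0$. Lemma 3.6, with $J$ large and fixed, gives $\operatorname{Av}W^{(i)}\le1/m$ for $\sigma_i\le(1-\epsilon)\log m$. So each of the $N+1$ integrals in (3.3) has average at least $(1-\epsilon)\log m-O(1)$. Move the excess into $\Theta$. Then
$$\operatorname{Av}(R_d+R'+\Theta)=\big(K+tH+(N+1)\epsilon H\big)\log m+O(1).$$
Lemma 2.1(b) gives $\limsup\psi_m/\log m\le P(t)\cdot\Gamma+O(\epsilon)$.

\medskip\noindent{\bf Lower bound.}
We produce sections on $\ev^{-1}(\Gamma)$ and apply (2.1), for each $d$. The scaling parameter $\varepsilon$ of (2.1) tends to $0$ before $m$ tends to $\infty$.

Choose an ample $\Q$-divisor $D$ on $X'$, as close to $P(t)$ as we wish, and $t'<t$, such that $K_{X'}+t'H-D$ is big. Choose $G$ with $K_{X'}+G$ ample and $t'H-D-G$ big. Let $y\in\Gamma$ be very general, and put $l=m-1$.

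On $C_y$ we may use $f$ modulo $x^m$ as coordinates in place of the $w_i$ modulo $x^m$. The description in the proof of Lemma 3.4 then gives an equivariant isomorphism
$$C_y\cong\mathcal J_y\times C'_y,$$
where $\mathcal J_y$ is the space of $l$-jets of curves in $X$ at $y$. So $\Psi(\mathcal J_y)\Psi(C'_y)=W_d$. We construct three families of sections.

\smallskip
(i) In formula (2.1) for $\mathcal J_y$, all but a fraction $o(1)$ comes from weights $w$ with $\varepsilon w=(1+o(1))ln$. For these, $\alpha=(1+o(1))\log m/\varepsilon$. By Lemma 2.3, the jet differentials on $X'$ of weight $w$, twisted by $(t'H-D)\log m/\varepsilon$, span a fraction $1-o(1)$ of the functions of weight $w$ on $\mathcal J_y$.

Such a differential pulls back to a regular section of $(t'\cH-\ev^*D)\log m/\varepsilon$ on the normalization of $\tilde M_d\setminus\{\eta=0\}$. To check this, multiply by generating sections of the multiple of $D$. The products descend, by Hartogs' theorem, to jet differentials on $X$ twisted by a multiple of $H$. Take an arc in $M_d^\circ$ tending to a point with $\eta\ne0$. Lemma 3.2(c) gives a map from a bidisc to $\hat X$, with at most an isolated zero and with the same $l$-jets along $x=0$. Evaluate the differential on this family of discs. The result is holomorphic away from that zero, hence everywhere.

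\smallskip
(ii) The cone $C'_y$ has dimension $O(m)$. So all but a fraction $o(1)$ of $\Psi(C'_y)$ comes from functions of weight at most $Cm/\varepsilon$. Its closure adds only points with $\eta=0$, by Lemma 3.4(c). There the sections of $\cH$ have weight at least $m$. By (V3), asymptotically all these functions extend to sections of $\big((t-t')\log m\cdot\cH+\sum\cQ_i\big)/\varepsilon$ on the closure, and then on $M_d$. Sections that are linearly independent on $C'_y$ are linearly independent over the functions on $\mathcal J_y$.

\smallskip
(iii) The line bundle $D\log m/\varepsilon$ has about $(D\cdot\Gamma)\log m/\varepsilon$ sections on $\Gamma$.

\smallskip
Products of sections from (i) and (ii) are linearly independent on $C_y$, hence over the function field of $\Gamma$. So the triple products are linearly independent sections of $L/\varepsilon$ on the normalization of $\ev^{-1}(\Gamma)\setminus\{\eta=0\}$. Their weights are $O(m)/\varepsilon$, so (V3) applies. By (2.1),
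$$R_d\cdot\Gamma\ge(1-o(1))\,W_d\,(D\cdot\Gamma)\log m,$$
uniformly in $d$. Average over $d$, and let $D\to P(t)$. $\Box$

\hd{Proof of Theorem 1.1} Rescaling the divisor rescales all thresholds, so we may assume that $H$ is very ample. Fix $t_0>0$. Choose $X'$ as in Section 2.1, and then the coordinates as in Section 3.1.

By Proposition 4.2, Lemma 2.4 applies to $\psi_m$ with $b=b(X)$. By Proposition 5.1, $P(t)\cdot\Gamma$ is a polynomial near every $t>t_0$ outside the set $S$. By Lemma 2.1(a), every threshold greater than $t_0$ lies in $S$. So there are at most $b(X)$ of them.

Since $t_0$ is arbitrary, there are at most $b(X)$ distinct thresholds in all. Each occurs in only finitely many steps, so the program terminates. $\Box$

\hd{Proof of Corollary 1.2} Let $H$ be a very general ample real class. A curve on $X_i$ defines a rational class in $N_1(X)$, by pairing with transforms of divisors. Two $K$-negative rational classes with the same ratio of $K$-degree to $H$-degree are positively proportional. So $K_{X_i}+\lambda_iH_i$ vanishes on exactly one extremal ray.

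Suppose that $\lambda_i=\lambda_{i+1}>0$. Then the rays of these two steps are proportional. The second is therefore trivial on the pull-back of an ample divisor from the base of the first contraction. But every curve of $X_{i+1}$ contracted over that base is $K$-positive. This is a contradiction, so the thresholds are distinct.

By the cone theorem, the nef cone of $X_i$ is locally polyhedral near these threshold classes. So any finite initial part of the program is also an MMP with scaling of a nearby rational class, and its thresholds remain distinct. By Theorem 1.1 it has at most $b(X)$ steps. $\Box$

\hd{Proof of Theorem 1.3} Let $\lambda$ be a threshold for the integral ample divisor $H$. For each large integer $a$, the proof of Theorem 1.1 applies to the very ample divisor $aH$. It shows that $\lambda/a$ lies in a set $S$ as in Lemma 2.4. So $\lambda/a$ is rational, with numerator at most $b(X)$. Take $a$ prime to the numerator of $\lambda$. $\Box$

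\end{document}
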